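\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\sff}{\mathrm{I\!I}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\biRic}{biRic}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable minimal hypersurfaces in closed $4$-manifolds]{Stable minimal hypersurfaces in closed nonnegatively curved $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete two-sided stable minimal hypersurface immersed in a closed $4$-manifold of nonnegative sectional curvature is totally geodesic and has vanishing normal Ricci curvature. The scalar curvature is not assumed to be positive. In ambient dimensions five and six the same conclusion holds unless there is a totally geodesic hypersurface along which the Ricci tensor has nullity at least three.
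\end{abstract}

\maketitle

\section{Introduction}

A basic question about stable minimal hypersurfaces is which ambient curvature conditions force them to be totally geodesic. Let $M^n\to(X^{n+1},g)$ be a complete, connected, two-sided minimal immersion without boundary, with unit normal $\nu$ and second fundamental form $A$. Stability means that
\begin{equation}\label{eq:stability}
Q(\varphi):=\int_M|\nabla\varphi|^2-q\varphi^2\geq0,
\qquad q:=|A|^2+\Ric_X(\nu,\nu),
\end{equation}
for all compactly supported Lipschitz functions $\varphi$. Suppose that $\Ric_X\geq0$. If $M$ is closed, the choice $\varphi=1$ gives $q\equiv0$. For $n=2$, Schoen and Yau \cite{SY} proved that $q\equiv0$ also when $M$ is noncompact; see also Fischer-Colbrie and Schoen \cite{FCS}.

For flat $X$ the question is the stable Bernstein problem. It was solved in $\R^4$ by Chodosh and Li \cite{CL}, in $\R^5$ by Chodosh, Li, Minter and Stryker \cite{CLMS}, in $\R^6$ by Mazet \cite{Mazet}, and in $\R^7$ by Hong, Li and Wang \cite{HLW}. At the other extreme, Shen and Ye \cite{ShenYe} and Catino, Mastrolia and Roncoroni \cite{CMR} showed that $M$ cannot exist if $X$ is closed, $\sec_X>0$ and $n\leq5$. Between these cases lies the following theorem of Chodosh, Li and Stryker.

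\begin{theorem}[{\cite[Corollary 1.6]{CLS}}]\label{thm:CLS}
If $X^4$ is closed, $\sec_X\geq0$, and the scalar curvature of $X$ is positive, then $q\equiv0$ on every complete two-sided stable minimal hypersurface in $X$.
\end{theorem}

Hong and Wang extended this to all complete manifolds of dimension four \cite{HW4} and five \cite{HW5} with $\sec_X\geq0$ and uniformly positive scalar curvature. In dimension four it is natural to ask whether $\sec_X\geq0$ alone is enough. For noncompact $X$ it is not. There are positively curved metrics on $\R^4$ containing stable minimal hypersurfaces \cite[Example 1.2]{CLS}, and these need not be totally geodesic \cite{HW4}. To our knowledge the question has remained open for closed $X$.

The proofs in \cite{CLS,HW4,HW5} use the positive scalar curvature to show that the universal cover of $M$ is parabolic. Without that hypothesis parabolicity is false. Give $\Sph^2$ a nonnegatively curved metric containing a flat cylinder, and let $\gamma$ be a closed geodesic of the cylinder. Then $\gamma\times T^2\subset\Sph^2\times T^2$ is stable, and its universal cover is the flat $\R^3$. On the other hand, the argument of \cite{CL} for $\R^4$ rests on the Simons identity, which acquires uncontrolled terms when $X$ is curved.

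Our main result answers the question for closed manifolds.

\begin{theorem}\label{thm:main}
Let $X^4$ be a closed Riemannian manifold with $\sec_X\geq0$. Then every complete two-sided stable minimal immersion $M^3\to X^4$ is totally geodesic and satisfies $\Ric_X(\nu,\nu)\equiv0$.
\end{theorem}

Nothing is assumed about the volume growth, topology or embeddedness of $M$. The theorem applies, for instance, to the boundary of every smooth convex body in $\R^5$. One step of the proof works up to ambient dimension six.

\begin{definition}
A complete totally geodesic immersed hypersurface $P\to X$ is \emph{degenerate} if, at every point of $P$, the kernel of $\Ric_X$ contains the normal line of $P$ and has dimension at least three.
\end{definition}

\begin{theorem}\label{thm:higher}
Let $3\leq n\leq5$, and let $X^{n+1}$ be a closed manifold with $\sec_X\geq0$ that contains no degenerate hypersurface. Then $q\equiv0$ on every complete two-sided stable minimal hypersurface in $X$. In particular, this holds if $X^6$ is closed, $\sec_X\geq 0$, and $\Ric_X$ has rank at least four everywhere.
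\end{theorem}

The analogue of Theorem \ref{thm:main} fails in flat tori of dimension at least eight, since $\R^8$ contains nonflat complete stable minimal hypersurfaces \cite{HS}. We do not settle the general closed case in dimensions five, six and seven.

Our starting point is the method that Hong and Wu \cite{HongWu} used for free boundary hypersurfaces in Euclidean balls, where the ambient curvature also fails to be positive. They first recover positive bi-Ricci curvature in the spectral sense, then construct separating $\mu$-bubbles of bounded volume, and finally use Jacobian comparison to bound the volume of an annular block by the volume of a bubble. We follow this scheme to prove Theorem \ref{thm:higher}. In \cite{HongWu} the positivity comes from a conformal change. Here it comes from a compactness argument, which can fail only if some limit of $M$ is degenerate.

Two further steps lead to Theorem \ref{thm:main}. First, we show that a closed nonnegatively curved $4$-manifold containing a degenerate hypersurface has Euler characteristic zero. The hypersurface may cross itself and need not be closed, so we study the complementary components of its closure. They are convex, and each has a parallel vector field on its universal cover. This settles the case in which $\pi_1(X)$ is finite.

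Second, if $\pi_1(X)$ is infinite, then $X$ is covered by $Y\times\R^k$, and the $\R^k$-component $v$ of $\nu$ is a Jacobi field. Where $v\neq0$, the hypersurface moves across $Y$ and must meet its curvature. We express this by a divergence identity. It yields cutoff functions with $\int|v|^2|\nabla\eta|^2\to0$, although $M$ may be nonparabolic. It follows that $M$ is a cylinder or a graph, and both cases can be handled directly.

\vskip.2cm
Section \ref{sec:end} treats the limits and the ends of $M$. Section \ref{sec:biric} contains the spectral bi-Ricci inequality. The volume estimates and the proof of Theorem \ref{thm:higher} are in Section \ref{sec:bubble}. Degenerate hypersurfaces in $4$-manifolds are studied in Section \ref{sec:euler}, and Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Two estimates for Green potentials are deferred to the appendix.

\section{Limit Hypersurfaces and One End}\label{sec:end}

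Throughout, $X^{n+1}$ is closed with $\sec_X\geq0$, we have $3\leq n\leq5$, and $M\to X$ is a complete two-sided stable minimal immersion. Both theorems are proved by contradiction, so we assume that
\[
q\not\equiv0.
\]
Then $M$ is noncompact, and by \cite[Theorem 1]{FCS} stability is equivalent to the existence of a function $u>0$ with $\Delta u+qu=0$. This function lifts to covers, so \emph{we also assume that $M$ is simply connected}.

We will use two standard facts. If $\Delta f+qf=0$ and $\eta$ is Lipschitz with compact support, then
\begin{equation}\label{eq:jacobi}
Q(\eta f)=\int_Mf^2|\nabla\eta|^2.
\end{equation}
Since $A$ is trace-free, the Gauss equation gives, for every unit vector $e$,
\begin{equation}\label{eq:ricci}
\Ric_M(e,e)\geq-|Ae|^2\geq-\tfrac{n-1}{n}|A|^2\geq-\tfrac{n-1}{n}q.
\end{equation}

\subsection{Limit hypersurfaces}
The stable Bernstein theorems and a blow-up argument give $\sup_M|A|\leq C(X)$; see \cite[Lemma 2.4]{CLS} and \cite[Proposition 5.1]{HongWu}. Hence $M$ is locally a graph at a fixed scale, with all derivatives bounded. For any points $p_j\in M$, a subsequence of the pointed immersions $(M,p_j)$ therefore converges smoothly to a complete two-sided minimal immersion $P\to X$. We call $P$ a \emph{limit} of $M$.

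\begin{lemma}\label{lem:average}
Let $V\geq0$ be a bounded function on $M$ and let $E\subset M$ be measurable. Suppose that there are $R,c>0$ with $\int_{B_R(p)}V\geq c$ for all $p\in E$. Then, for all compactly supported Lipschitz functions $\varphi$,
\[
\int_E\varphi^2\leq C\int_M|\nabla\varphi|^2+V\varphi^2.
\]
\end{lemma}

\begin{proof}
Let $p\in E$ and let $\bar\varphi$ be the mean of $\varphi$ on $B=B_R(p)$. Since $\Ric_M$ is bounded below, $\Vol(B)\leq C$ and $\int_B(\varphi-\bar\varphi)^2\leq C\int_B|\nabla\varphi|^2$; see \cite{Buser}. Moreover,
\[
c\bar\varphi^2\leq2\int_BV\varphi^2+2\sup V\int_B(\varphi-\bar\varphi)^2.
\]
Thus $\int_B\varphi^2\leq C\int_B|\nabla\varphi|^2+V\varphi^2$. Now sum over a maximal $R$-separated subset of $E$. The corresponding balls cover $E$ with bounded overlap.
\end{proof}

\subsection{The number of ends}
Write $\lambda_{\Ric}$ for the least eigenvalue of the Ricci tensor. We need the spectral splitting theorem.

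\begin{theorem}[\cite{APX,CMMR}]\label{thm:splitting}
Let $N^n$ be a complete manifold with at least two ends, and let $0\leq\gamma<4/(n-1)$. If $\int_N\gamma|\nabla\varphi|^2+\lambda_{\Ric}\varphi^2\geq0$ for all $\varphi\in C_c^\infty(N)$, then $N$ is isometric to the product of $\R$ and a closed manifold.
\end{theorem}

\begin{proposition}\label{prop:one-end}
$M$ has exactly one end. Consequently, every closed connected embedded hypersurface of $M$ bounds a compact region.
\end{proposition}

\begin{proof}
By \eqref{eq:stability} and \eqref{eq:ricci}, the inequality in Theorem \ref{thm:splitting} holds with $\gamma=(n-1)/n$. This is less than $4/(n-1)$ for $n\leq5$. If $M$ had at least two ends, it would have linear volume growth, and \eqref{eq:stability} would give $q\equiv0$. For the last assertion, note that such a hypersurface separates the simply connected manifold $M$, and only one side can be unbounded.
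\end{proof}

\section{Spectral Positivity of the Weighted Bi-Ricci Curvature}\label{sec:biric}

Fix $\alpha=9/10$. For an orthonormal basis $e_1,\dots,e_n$ of $T_pM$, we use the weighted bi-Ricci curvature of \cite{Mazet},
\[
\biRic_\alpha(e_1,e_2)=\sum_{i=2}^n\sec_M(e_1,e_i)+\alpha\sum_{j=3}^n\sec_M(e_2,e_j).
\]
Let $\Lambda(p)$ be its minimum over all such bases. Let $\beta(p)\geq0$ be the minimum of the same expression with $\sec_X$ in place of $\sec_M$. Both functions are continuous and bounded.

\begin{proposition}\label{prop:weight}
Suppose that $X$ contains no degenerate hypersurface. Then there are $\delta>0$ and a smooth function $w>0$ on $M$ with
\begin{equation}\label{eq:weight}
-\Delta w\geq(\delta-\Lambda)w.
\end{equation}
\end{proposition}

\begin{proof}
By the Gauss equation, the contribution of $A$ to $-\biRic_\alpha(e_1,e_2)$ is
\[
(1-\alpha)|Ae_1|^2+\alpha\Big(A_{11}^2+A_{11}A_{22}+A_{22}^2+\sum_{i\geq2}A_{1i}^2+\sum_{j\geq3}A_{2j}^2\Big).
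\]
Put $s_\pm=A_{11}\pm A_{22}$. Since $A$ is trace-free and $n\leq5$,
\[
A_{11}^2+A_{11}A_{22}+A_{22}^2=\tfrac34s_+^2+\tfrac14s_-^2
\leq\tfrac9{10}\Big(\tfrac12s_+^2+\tfrac12s_-^2+\tfrac13s_+^2\Big)\leq\tfrac9{10}\sum_iA_{ii}^2.
\]
Each off-diagonal entry occurs twice in $|A|^2$, and $|Ae_1|^2\leq\frac45|A|^2$. Hence $\Lambda\geq\beta-\frac9{10}|A|^2$, and stability gives
\begin{equation}\label{eq:slack}
\int_M|\nabla\varphi|^2+\Lambda\varphi^2\geq\frac1{20}\int_M|\nabla\varphi|^2+(q+\beta)\varphi^2.
\end{equation}

We claim that there are $R,c>0$ with $\int_{B_R(p)}(q+\beta)\geq c$ for all $p\in M$. Otherwise some limit $P$ of $M$ has $q\equiv0$ and $\beta\equiv0$. It is totally geodesic, and all planes containing $\nu$ have zero ambient curvature. If a basis realizes $\beta=0$, it follows that $\Ric_X(e_1,e_1)=\Ric_X(e_2,e_2)=0$. So $P$ is degenerate, contrary to our assumption.

By Lemma \ref{lem:average}, the right side of \eqref{eq:slack} is at least $2\delta\int_M\varphi^2$ for some $\delta>0$. Choose a smooth function $V$ with $\delta-\Lambda\leq V\leq2\delta-\Lambda$. The operator $-\Delta-V$ is nonnegative, so \cite[Theorem 1]{FCS} provides $w>0$ with $-\Delta w=Vw$.
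\end{proof}

\section{Volume Estimates of $\mu$-Bubbles and Annular Blocks}\label{sec:bubble}

In this section we assume \eqref{eq:weight} and adapt \cite[Sections 4 and 5]{HongWu}. The computation on the bubble goes back to \cite{CLMS,Mazet}. Fix $o\in M$ and write $B_r=B_r(o)$.

\subsection{Separating $\mu$-bubbles}
We recall the volume comparison of Antonelli and Xu.

\begin{theorem}[\cite{AX}]\label{thm:AX}
Let $\Sigma^m$ be closed and connected, with $m\geq3$. Let $0\leq\theta\leq\frac{m-1}{m-2}$ and $\lambda>0$. If $\int_\Sigma\theta|\nabla\psi|^2+\lambda_{\Ric}\psi^2\geq(m-1)\lambda\int_\Sigma\psi^2$ for all smooth $\psi$, then $\Vol(\Sigma)\leq\lambda^{-m/2}\Vol(\Sph^m)$.
\end{theorem}

\begin{proposition}\label{prop:bubble}
There are constants $L,V_0$ such that for every $r\geq1$ there is a smooth compact region $D_r\supset B_r$ with $\p D_r\subset B_{r+L}$ and $\Vol(\p D_r)\leq V_0$.
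\end{proposition}

\begin{proof}
Let $\rho$ be smooth with $|\rho-\dist(o,\cdot)|\leq1$ and $|\nabla\rho|\leq2$. Put $L_0=4\pi\sqrt{3/\delta}$ and $L=L_0+4$. Choose regular values $r_1\in[r+1,r+2]$ and $r_2\in[r_1+L_0,r_1+L_0+1]$ of $\rho$. On the band $\{r_1<\rho<r_2\}$ define
\[
h=\sqrt{3\delta}\,\cot\frac{\pi(\rho-r_1)}{r_2-r_1},
\qquad\text{so that}\qquad
|\nabla h|\leq\frac\delta2+\frac{h^2}6.
\]
Let $\Omega_0$ be the sublevel set of $\rho$ at a regular value in $(r_1,r_2)$. We minimize
\[
\int_{\p^*\Omega}w-\int_M(\chi_\Omega-\chi_{\Omega_0})hw
\]
among Caccioppoli sets for which $\Omega\triangle\Omega_0$ is compactly contained in the band. Since $n\leq7$, there is a minimizer $\Omega$, and $\p\Omega$ is a smooth closed hypersurface in the band; see \cite[Section 3]{CLbubble}.

Let $\Sigma$ be a component of $\p\Omega$, with outward normal $N$, second fundamental form $B$ and mean curvature $H$. Put $y=\p_N\log w$. The first variation gives $H+y=h$, and the second gives
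\[
\int_\Sigma w|\nabla\phi|^2-\phi^2\Delta_\Sigma w
\geq\int_\Sigma\Big(-\frac{\Delta w}w+|B|^2+\Ric_M(N,N)+y^2+Hy+\p_Nh\Big)w\phi^2.
\]
For $\phi=w^{-1/2}\psi$, the left side equals
\[
\int_\Sigma|\nabla\psi|^2+\psi\langle\nabla\psi,\nabla^\Sigma\log w\rangle-\tfrac34\psi^2|\nabla^\Sigma\log w|^2\leq\frac43\int_\Sigma|\nabla\psi|^2.
\]
Let $e_1\in T\Sigma$ be a unit vector realizing $\lambda^\Sigma_{\Ric}$, and put $b=B_{11}$. By the Gauss equation,
\[
\Ric_M(N,N)=\biRic_\alpha(N,e_1)-\alpha\lambda_{\Ric}^\Sigma+\alpha(Hb-|Be_1|^2).
\]
Since $\dim\Sigma\leq4$, we have $|B|^2-\alpha|Be_1|^2\geq\frac1{10}b^2+\frac13(H-b)^2$. Therefore
\begin{align*}
|B|^2+\alpha(Hb-|Be_1|^2)+y^2+Hy
&\geq\tfrac{13}{30}b^2+\tfrac7{30}bH+\tfrac1{12}H^2+\big(y+\tfrac H2\big)^2\\
&\geq\tfrac1{20}H^2+\big(y+\tfrac H2\big)^2\geq\tfrac16h^2.
\end{align*}
Combining this with \eqref{eq:weight} and the bound for $|\nabla h|$, we obtain
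\[
\int_\Sigma\tfrac43|\nabla\psi|^2+\alpha\lambda_{\Ric}^\Sigma\psi^2\geq\frac\delta2\int_\Sigma\psi^2.
\]
If $n=3$, the choice $\psi=1$ and the Gauss--Bonnet theorem bound $\Vol(\Sigma)$. If $n=4$ or $5$, Theorem \ref{thm:AX} applies with $\theta=\frac4{3\alpha}=\frac{40}{27}<\frac32$. In all cases $\Vol(\Sigma)\leq V_0(\delta)$.

A generic proper path from $o$ to infinity crosses $\p\Omega$ an odd number of times, so it crosses some component $\Sigma$ an odd number of times. By Proposition \ref{prop:one-end}, this component bounds a compact region $D_r$, which then contains $o$. The ball $B_r$ is connected and misses $\Sigma$, so $B_r\subset D_r$.
\end{proof}

\subsection{Annular blocks}
The next lemma is the Jacobian comparison argument of \cite[Section 5]{HongWu}. It needs no diameter bound for the bubble.

\begin{lemma}\label{lem:block}
The blocks $M_r=B_{r+L+1}\setminus(B_{r+L}\cup D_r)$ satisfy $\sup_{r\geq1}\Vol(M_r)<\infty$.
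\end{lemma}

\begin{proof}
Write the volume element in polar coordinates at $o$ as $J(t,\theta)\,dt\,d\theta$, and let $\gamma_\theta$ be the radial geodesics. Fix $s\in[r+L,r+L+1]$. Let $\Theta_s$ be the set of directions whose cut time exceeds $s$ and for which $\gamma_\theta(s)\notin D_r$. For $\theta\in\Theta_s$, the geodesic $\gamma_\theta$ first meets $\Sigma=\p D_r$ at a time $t(\theta)\in[r,r+L]$. Choose $\kappa>0$ with $\Ric_M\geq-(n-1)\kappa^2$. Then
\[
J(s,\theta)\leq\Big(\frac{\sinh\kappa s}{\sinh\kappa t(\theta)}\Big)^{n-1}J(t(\theta),\theta)\leq C\,J(t(\theta),\theta),
\]
with $C$ independent of $r\geq1$. Off the cut locus, the radial projection of $\Sigma$ to the unit sphere in $T_oM$ is smooth and has Jacobian at most $1/J$. The area formula gives $\int_{\Theta_s}J(t(\theta),\theta)\,d\theta\leq\Vol(\Sigma)$. Integrating in $s$, we find $\Vol(M_r)\leq CV_0$.
\end{proof}

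\begin{proof}[Proof of Theorem \ref{thm:higher}]
Suppose that $q\not\equiv0$, so that Proposition \ref{prop:weight} applies. Define $\varphi_r=1$ on $D_r$, and $\varphi_r=\min\{1,(r+L+1-\dist(o,\cdot))_+\}$ outside $D_r$. This function is Lipschitz with compact support, and $|\nabla\varphi_r|\leq\chi_{M_r}$ almost everywhere. The blocks with integer $r$ are disjoint. Hence $\frac1j\sum_{r=j+1}^{2j}\varphi_r$ has Dirichlet energy at most $C/j$ and equals $1$ on $B_j$. By \eqref{eq:stability}, $\int_{B_j}q\leq C/j$ for all $j$, a contradiction.
\end{proof}

\section{Degenerate Hypersurfaces and the Euler Characteristic}\label{sec:euler}

This section does not involve $M$. Its purpose is the following result.

\begin{theorem}\label{thm:euler}
If a closed manifold $X^4$ with $\sec_X\geq0$ contains a degenerate hypersurface, then $\chi(X)=0$.
\end{theorem}

Let $P\to X$ be degenerate. At a point of $P$, every $2$-plane meets the kernel of $\Ric_X$ nontrivially, so $\Rm_X=0$ there. In particular $P$ is flat. Let $K$ be the closure of its image. Then $\Rm_X=0$ on $K$. Taking limits of the exponential maps of $P$, we see that through every point of $K$ passes a totally geodesic isometric immersion of $\R^3$ with image in $K$. We call these immersions \emph{flats}.

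We may assume that $K\neq X$. Put $d=\dist(\cdot,K)$, fix a component $U$ of $X\setminus K$, and let $m=\max_Ud$.

\subsection{Convexity of the complement}

\begin{lemma}\label{lem:convex}
There is a Riemannian $4$-manifold $\widehat U$ containing $U$, and a local isometry $\widehat U\to X$ extending the inclusion, such that the closure $\overline U$ of $U$ in $\widehat U$ is compact and locally convex. Its boundary $\p U$ is a Lipschitz hypersurface that is mapped into $K$, and $d$ is concave on $\overline U$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic in $X\setminus K$, and let $\sigma:[0,\ell]\to X$ be a shortest segment from $K$ to $\gamma(0)$. It is normal to a flat through $\sigma(0)$. Write $\gamma'(0)=a\sigma'(\ell)+E(\ell)$, where $E$ is parallel and normal along $\sigma$. The curve
\[
s\longmapsto\exp_{\sigma(s)}\big(tE(s)+t\tfrac{as}\ell\sigma'(s)\big)
\]
joins a point of that flat to $\gamma(t)$. Its length is an upper support function for $d(\gamma(t))$ at $t=0$, with second derivative $-\int_0^\ell\Rm_X(E,\sigma',\sigma',E)\leq0$. Hence $d\circ\gamma$ is concave.

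Choose $r>0$ so that all balls of radius at most $10r$ in $X$ are strongly convex. Every component $V$ of $B_r(y)\setminus K$ is convex. Indeed, the pairs in $V\times V$ whose connecting segment misses $K$ form a nonempty open set, and this set is closed by the concavity of $d$.

Take the disjoint union of the balls $B_r(x)$ with $x\in U$. Glue $B_r(x)$ to $B_r(x')$ along their whole intersection whenever they meet and the segment $xx'$ misses $K$. At a common point $y$, this condition says that $x$ and $x'$ lie in the same component of $B_r(y)\setminus K$. It therefore defines an equivalence relation. The quotient $\widehat U$ is a manifold, and it is Hausdorff because two balls are glued either along their whole intersection or not at all. The centers give an embedding of $U$. In the chart $B_r(x)$, the set $U$ appears as the component of $B_r(x)\setminus K$ containing $x$. This proves everything except compactness.

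The length space $\overline U$ is complete and locally compact, and its shortest paths are geodesics of $\widehat U$. If it were noncompact, it would contain a ray starting at a point where $d=m$. Along this ray $d$ is concave, nonnegative and at most $m$, hence equal to $m$. Then $U\subset X$ would contain infinitely many disjoint balls of radius $m$, which is impossible.
\end{proof}

We apply the soul construction of Cheeger and Gromoll \cite[Sections 1 and 2]{CG} to the compact locally convex set $\overline U$, on which $d=\dist(\cdot,\p U)$. It gives a closed connected totally geodesic submanifold $S\subset\{d=m\}$ of dimension at most three, such that $\overline U$ is homeomorphic to the normal disk bundle of $S$ and $\p U$ to the normal sphere bundle.

\subsection{Developing the boundary}
Let $\Gamma$ be the universal cover of a component of $\p U$, with its length metric.

\begin{lemma}\label{lem:develop}
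There is an orthonormal frame $e_1,\dots,e_4$ of $T\widehat U$ along $\Gamma$ that is parallel along all Lipschitz curves. There is also a $1$-Lipschitz map $x:\Gamma\to\R^4$ with $dx_i=\langle e_i,\cdot\rangle$ along these curves.
\end{lemma}

\begin{proof}
Consider the affine Levi-Civita connection, whose holonomy takes values in the group of Euclidean motions. Its curvature consists of $\Rm$ and the torsion, so it vanishes at the points of $\p U$. A Lipschitz loop that is contractible in $\p U$ bounds a Lipschitz disk in $\p U$. Mollify this disk in $\widehat U$. The resulting smooth disks have bounded Lipschitz constants, and the curvature along them tends to zero uniformly. Hence the affine holonomy of the loop is trivial. Parallel transport and development along curves in $\Gamma$ are thus independent of the path, and they define $e_i$ and $x$.
\end{proof}

\begin{lemma}\label{lem:soul}
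If $\pi_1(\overline U)$ is finite, then $S$ is a point.
\end{lemma}

\begin{proof}
Otherwise $\dim S\in\{2,3\}$, since $\pi_1(S)$ is finite. By the homotopy sequence of the sphere bundle, each component of $\p U$ has a finite or virtually cyclic fundamental group.

Let $\sigma:[0,m]\to\overline U$ be a shortest segment from a point $p\in\p U$ to a point of $S$. Since $d$ is constant on $S$, the segment is normal to $S$. Let $\Pi\subset T_p\widehat U$ be the parallel translate of $T_{\sigma(m)}S$. We claim that $\exp_p(\Pi)\subset\p U$.

This is the flat strip argument of \cite[Theorem 1.10]{CG}. Let $E$ be a unit parallel field along $\sigma$ with $E(0)\in\Pi$. By Berger's comparison lemma there is $t_0=t_0(X)>0$ such that, for $|t|\leq t_0$, the curve $s\mapsto\exp_{\sigma(s)}(tE(s))$ has length at most $m$. It joins a point of a flat to a point of $S$, so it is a shortest segment from $K$ to $S$. By the equality case, these curves sweep out a flat totally geodesic rectangle, which lies in $\overline U$. Repeating the argument from its sides proves the claim.

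Lift $\exp_p|_\Pi$ to a map $F:\Pi\to\Gamma$. Geodesics develop to straight lines, so $x\circ F$ is an affine isometric embedding. Thus $F$ does not decrease distances, while $\dist(F(0),F(z))\leq|z|$. A ball of radius $R$ in $\Gamma$ therefore contains at least $cR^2$ points at mutual distance at least $1$. This is impossible, because $\Gamma$ is quasi-isometric to a group of at most linear growth acting cocompactly on it.
\end{proof}

\subsection{A parallel vector field}
For smooth boundaries, rigidity statements like the next one are due to Schroeder and Strake \cite{SchroederStrake} and Hang and Wang \cite{HangWang}. Our boundary is only Lipschitz, so we apply Reilly's formula on approximating domains.

\begin{lemma}\label{lem:parallel}
If $S$ is a point, then $U$ carries a nonzero parallel vector field.
\end{lemma}

\begin{proof}
Now $\p U$ is a $3$-sphere, so $\Gamma=\p U$. Let $N$ denote outward unit normals. By Stokes' theorem,
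\begin{equation}\label{eq:flux}
\int_{\p U}\langle e_1,N\rangle=\pm\int_{\p U}dx_2\wedge dx_3\wedge dx_4=0,
\end{equation}
and likewise for the other $e_i$. In what follows $\varepsilon\to0$, and $c,C$ are independent of $\varepsilon$.

\emph{Extending the frame.} Take a maximal $\varepsilon$-separated set $\{p_l\}$ in $\p U$, and extend $e_i(p_l)$ to $B_{3\varepsilon}(p_l)$ by radial parallel transport. These extensions have covariant derivative $O(\varepsilon)$. On overlaps they differ by the holonomy of a loop of length $O(\varepsilon)$, hence by $O(\varepsilon^2)$. A partition of unity gives smooth fields $e_i^\varepsilon$ on the $\varepsilon$-neighborhood of $\p U$ with $|\nabla e_i^\varepsilon|\leq C\varepsilon$. Up to errors $O(\varepsilon^2)$, they are orthonormal and agree with $e_i$ on $\p U$.

\emph{Smoothing the domain.} Near a point of $\p U$, concavity shows that $d$ increases at a definite rate along the segments toward a fixed nearby point of $U$. Patching these directions gives a smooth field $T$ and $s_0>0$ with $Td\geq c$ almost everywhere on $\{0<d\leq s_0\}$. Smooth $d$ on $\{d\geq\varepsilon/4\}$ by the Riemannian convolution of Greene and Wu \cite{GW}. The result $\tilde d$ is as close to $d$ as we wish, and its Hessian has an arbitrarily small positive upper bound. It satisfies $|\nabla\tilde d|\leq2$, and $T\tilde d\geq c/2$ where $d\leq s_0/2$.

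Thus $\Omega=\{\tilde d>\varepsilon/2\}$ is a smooth connected domain with $\{d\geq\varepsilon\}\subset\Omega\Subset U$. On its boundary, $\sff=\nabla N\geq-\varepsilon$ and $\langle T,N\rangle\leq-c/4$. The flux of $T$ through $\p\Omega$ converges to its flux through $\p U$, so the volume of $\p\Omega$ is bounded above and below. Put $D=\{d\geq s_0/4\}$. Integration along the flow lines of $T$ gives
\begin{equation}\label{eq:trace}
\int_{\p\Omega}f^2\leq C\int_Df^2+C\int_\Omega|\nabla f|^2
\qquad\text{for } f\in H^1(\Omega).
\end{equation}

\emph{Reilly's formula.} One of the fields $e=e_i^\varepsilon$ satisfies $\int_{\p\Omega}\langle e,N\rangle^2\geq C^{-1}$. By \eqref{eq:flux} and the divergence theorem on $U\setminus\Omega$, we have $\int_{\p\Omega}\langle e,N\rangle=o(1)$. Solve the Neumann problem
\[
\Delta f=a\ \text{ in }\Omega,\qquad\p_Nf=\langle e,N\rangle\ \text{ on }\p\Omega,
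\]
where the constant $a$ is $o(1)$, and put $\omega=\nabla f$. For ambient vector fields along $\p\Omega$, set
\[
\mathcal B(Z,Z')=\int_{\p\Omega}\langle\nabla_{Z^\top}Z',N\rangle-\langle Z,N\rangle\dive_{\p\Omega}Z'.
\]
Integration by parts on $\p\Omega$ shows that $\mathcal B$ is symmetric. Integrating the divergence of $\nabla_\omega\omega-(\dive\omega)\omega$ gives
\[
\int_\Omega|\nabla\omega|^2+\Ric_X(\omega,\omega)-a^2=\mathcal B(\omega,\omega).
\]
The field $\psi=\omega-e$ is tangent to $\p\Omega$. Hence
\[
\mathcal B(\omega,\omega)=-\int_{\p\Omega}\sff(\psi,\psi)+\mathcal B(e+2\psi,e)\leq C\varepsilon\int_{\p\Omega}(1+|\omega|^2).
\]
Since $\int_{\p\Omega}|\omega|^2\geq C^{-1}$, we conclude that $\int_\Omega|\nabla\omega|^2\leq o(1)\int_{\p\Omega}|\omega|^2$. By \eqref{eq:trace} it follows that $\int_D|\omega|^2>0$ and
\[
\int_\Omega|\nabla\omega|^2\leq o(1)\int_D|\omega|^2.
\]
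Normalize $\omega$ in $L^2(D)$. A subsequence converges in $H^1_{\rm loc}(U)$ to a nonzero parallel field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
We claim that the universal cover of $U$ has a nonzero parallel vector field. If $\pi_1(\overline U)$ is finite, this follows from Lemmas \ref{lem:soul} and \ref{lem:parallel}. Otherwise the universal cover of $\overline U$ is a noncompact Alexandrov space of nonnegative curvature with a cocompact group of isometries. It contains a line, so it splits off a factor $\R$ by \cite[Theorem 10.5.1]{BBI}. The projection to this factor is affine along geodesics, and its gradient is the required field.

Thus at every point of $X\setminus K$ some nonzero vector annihilates $\Rm_X$, while $\Rm_X=0$ on $K$. The Chern--Gauss--Bonnet integrand vanishes identically, and $\chi(X)=0$.
\end{proof}

\section{Euclidean Factors and Proof of the Main Theorem}\label{sec:main}

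Now let $n=3$. By \cite[Section 9]{CG}, the universal cover of $X$ is $Y\times\R^k$, where $Y$ is closed and simply connected. Thus $k\in\{0,1,2,4\}$. We lift $M$ to this product. \emph{Until the final proof, assume that $k\in\{1,2\}$.} Write
\[
\nu=\xi+v,\qquad\xi\in TY,\quad v=(v_1,\dots,v_k)\in\R^k.
\]
Translations are isometries, so $\Delta v_a+qv_a=0$. Also $\Ric_X(\nu,\nu)=\Ric_Y(\xi,\xi)$.

The manifold $Y$ has dimension two or three, and it has no nonzero parallel vector field because $b_1(Y)=0$. Its holonomy group is connected, hence equal to $SO(2)$ or $SO(3)$. So parallel transport acts transitively on the unit tangent bundle $SY$. Since $Y$ is not flat, the open set
\[
\mathcal O=\{z\in SY:\Ric_Y(z,z)>0\}
\]
is nonempty. Every unit vector can therefore be carried into $\mathcal O$ by parallel transport along a broken geodesic.

\subsection{A divergence identity}
We first deal with the set where $v$ is large.

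\begin{lemma}\label{lem:large}
For all compactly supported Lipschitz functions $\varphi$,
\[
\int_{\{|v|\geq1/2\}}\varphi^2\leq C\int_M|\nabla\varphi|^2.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:average} and stability, it suffices to find $R,c>0$ such that $\int_{B_R(p)}q\geq c$ whenever $|v(p)|\geq1/2$. If there are none, then after translations $M$ has a limit $P\to Y\times\R^k$ with $q\equiv0$, on which $v$ is a nonzero constant. The field $\xi$ is parallel along $P$, and $\Ric_Y(\xi,\xi)=0$.

For $e\in TY$, the vector $e-\langle e,\xi\rangle v/|v|^2$ is tangent to $P$. Since $P$ is complete and totally geodesic, broken geodesics of $Y$ lift to $P$. If $\xi\neq0$, we could then transport $\xi/|\xi|$ into $\mathcal O$, a contradiction. So $\xi=0$, and $P$ covers the simply connected manifold $Y\times v^\perp$. Hence $P=Y\times v^\perp$.

If $k=1$, then $P$ is compact, and so is $M$, which is false. If $k=2$, let $t$ be the linear coordinate in the direction $v^\perp$. It is harmonic on $M$. By smooth convergence, a slice $Y\times\{\mathrm{pt}\}$ gives a closed embedded surface in $M$ across which $\nabla t$ has nonzero flux. This contradicts Proposition \ref{prop:one-end}.
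\end{proof}

Let $W:SY\to TY$ be a smooth map preserving base points. Denote by $\nabla^HW$ its covariant derivative when the argument is parallel transported, and by $\dive^HW$ the trace of this derivative. Equivalently, $\dive^HW$ is the divergence of the horizontal lift of $W$ with respect to the Liouville measure.

\begin{lemma}\label{lem:transport}
There is such a map $W$ with $\dive^HW(z)\geq1-C\Ric_Y(z,z)$ for all $z\in SY$.
\end{lemma}

\begin{proof}
Let $V^H$ be the horizontal lift of a smooth vector field on $Y$. If $f_t$ is the push-forward of a smooth density $f_0$ by the flow of $V^H$, then
\[
f_0-f_1=\dive\Big(V^H\int_0^1f_t\,dt\Big).
\]
Every point of $SY$ has a neighborhood that is carried into $\mathcal O$ by a finite composition of such flows. Apply the identity repeatedly to the members of a finite partition of unity subordinate to these neighborhoods. Summing gives $1-f=\dive^HW$, where $f$ is smooth with compact support in $\mathcal O$. In particular $f(z)\leq C\Ric_Y(z,z)$.
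\end{proof}

\begin{proposition}\label{prop:divergence}
For all compactly supported Lipschitz functions $\varphi$,
\begin{equation}\label{eq:divergence}
\int_M|v|^2\varphi^2\leq C\int_M|\nabla\varphi|^2+C\int_M|\nabla v|\varphi^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. For any unit vector $\nu=\xi+v$ tangent to $Y\times\R^k$, set
\[
W_0(\nu)=\zeta(|v|^2)\,W(\xi/|\xi|),\qquad Z(\nu)=|v|^2W_0-\langle W_0,\xi\rangle v.
\]
Then $Z$ is smooth, $|Z|\leq C|v|$ and $\langle Z,\nu\rangle=0$. Evaluating at the unit normal gives a tangent vector field on $M$.

We compute $\dive_MZ$ by the chain rule. When $\nu$ is parallel transported, the derivative of $Z$ in a direction $e$ is
\[
|v|^2\nabla_e^HW_0-\langle\nabla_e^HW_0,\xi\rangle v.
\]
This is orthogonal to $\nu$ for every $e$, so its trace over $TM$ equals its trace over the whole ambient tangent space. It vanishes for $e\in\R^k$, so the trace is $|v|^2\zeta\dive^HW$. The remaining terms come from $\nabla\nu$. Each contains either a derivative of $v$ or an undifferentiated factor $v$, so they are bounded by $C(|\nabla v|+|v||A|)$.

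Where $\zeta\neq0$ we have $|\xi|^2\geq\frac12$, and hence $\Ric_Y(\xi,\xi)/|\xi|^2\leq2q$. By Lemma \ref{lem:transport} and Young's inequality,
\[
\dive_MZ\geq\tfrac12|v|^2-C\big(q+|\nabla v|+\chi_{\{|v|\geq1/2\}}\big).
\]
On the other hand,
\[
\int_M\varphi^2\dive_MZ\leq C\int_M|v||\varphi||\nabla\varphi|\leq\frac14\int_M|v|^2\varphi^2+C\int_M|\nabla\varphi|^2.
\]
Stability and Lemma \ref{lem:large} complete the proof.
\end{proof}

\subsection{A Liouville theorem for the translation fields}
We remove the last term of \eqref{eq:divergence} by a second use of stability. The test function is a variant of the tilt function of Schoen and Simon \cite{SS}.

\begin{lemma}\label{lem:key}
Let $0\leq\eta\leq1$ be Lipschitz with compact support, and let $\lambda\geq0$ be locally Lipschitz. Then
\begin{equation}\label{eq:key}
\int_M\eta^2\lambda^2|v|^2\leq C_1\int_M(|v|^2+\lambda^2)|\nabla\eta|^2+|\nabla\lambda|^2+\lambda^4,
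\end{equation}
where $C_1$ is independent of $\eta$ and $\lambda$.
\end{lemma}

\begin{proof}
Put $\varphi=\eta\lambda$ and
\[
I=\int_M|v|^2\varphi^2,\qquad J=\int_M\eta^2\lambda^4,\qquad E=\int_M|v|^2|\nabla\eta|^2+|\nabla\varphi|^2.
\]
Fix $a$ and let $f=\eta v_a$. Almost everywhere,
\[
|\nabla f|^2+|\nabla\varphi|^2=\big|\nabla\sqrt{f^2+\varphi^2}\big|^2+\frac{|\varphi\nabla f-f\nabla\varphi|^2}{f^2+\varphi^2},
\]
where the quotient is taken to be zero if $f=\varphi=0$. Since $Q(\sqrt{f^2+\varphi^2})\geq0$, identity \eqref{eq:jacobi} gives
\[
\int_M\frac{|\varphi\nabla f-f\nabla\varphi|^2}{f^2+\varphi^2}\leq Q(f)+Q(\varphi)\leq E.
\]
We have $\int_M\lambda^2(f^2+\varphi^2)\leq I+J$ and
\[
\varphi^2\nabla v_a=\lambda(\varphi\nabla f-f\nabla\varphi)-\eta\lambda^2v_a\nabla\eta+\varphi v_a\nabla\varphi.
\]
The Cauchy--Schwarz inequality, applied to each of the three terms, yields $\int_M\varphi^2|\nabla v_a|\leq3\sqrt{E(I+J)}$. By \eqref{eq:divergence}, $I\leq CE+C\sqrt{E(I+J)}$. Hence $I\leq C(E+J)$, which implies \eqref{eq:key}.
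\end{proof}

\begin{proposition}\label{prop:liouville}
If $u>0$ solves $\Delta u+qu=0$, then $v/u$ is a constant vector.
\end{proposition}

\begin{proof}
Let $G$ be the Green potential constructed in the appendix, and let $\sigma=|\nabla\log G|$. By Lemma \ref{lem:L4}, $\sigma$ is bounded and $\int_M|\nabla\sigma|^2+\sigma^4<\infty$. For $\varepsilon>0$ put
\[
\eta_\varepsilon=\frac G{G+\varepsilon},\qquad\text{so that}\qquad|\nabla\eta_\varepsilon|=\eta_\varepsilon(1-\eta_\varepsilon)\sigma.
\]
Note that $\eta_\varepsilon\sigma\leq|\nabla G|/\varepsilon$ is square integrable. With $G_j$ as in the appendix, the compactly supported functions $G_j/(G_j+\varepsilon)$ increase to $\eta_\varepsilon$, and their gradients converge in $L^2$. So \eqref{eq:key} holds for $\eta=\eta_\varepsilon$ and $\lambda=\sqrt{C_1+1}\,\sigma$. Absorbing the term $C_1\int|v|^2|\nabla\eta_\varepsilon|^2$ into the left side, we get
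\[
\int_M\eta_\varepsilon^2\sigma^2|v|^2\leq C\int_M|\nabla\sigma|^2+\sigma^4.
\]
Letting $\varepsilon\to0$ gives $\int_M\sigma^2|v|^2<\infty$.

We finish with the quotient argument of \cite{BCN}. Apply \eqref{eq:jacobi} to both $u$ and $v_a$, and use the same approximation. This gives
\[
\int_Mu^2\Big|\nabla\frac{\eta_\varepsilon v_a}u\Big|^2\leq\int_Mv_a^2|\nabla\eta_\varepsilon|^2\leq\int_M(1-\eta_\varepsilon)^2\sigma^2|v|^2.
\]
The right side tends to zero by dominated convergence, and $\eta_\varepsilon\to1$ in $C^1_{\rm loc}$. Hence $\nabla(v_a/u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $q\not\equiv0$. As above, $M$ is simply connected and immersed in $Y\times\R^k$.

If $k=4$, then $M$ is a hyperplane by \cite{CL}, a contradiction. If $k=0$, then $\chi(Y)=2+b_2(Y)>0$. By Theorem \ref{thm:euler}, $Y$ contains no degenerate hypersurface, and Theorem \ref{thm:higher} gives $q\equiv0$.

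Let $k\in\{1,2\}$. By Proposition \ref{prop:liouville}, either some constant unit vector $\p_t\in\R^k$ is everywhere tangent to $M$, or $k=1$ and $v$ never vanishes.

In the first case $\p_t$ is parallel on $M$. Hence $M=\Sigma\times\R$, where $\Sigma$ is a complete two-sided minimal surface in the $3$-manifold $Y\times\R^{k-1}$. Test functions $\phi(y)\psi(t/R)$ with $R\to\infty$ show that $\Sigma$ is stable. The theorem of Schoen and Yau \cite{SY} recalled in the introduction gives $q\equiv0$.

In the second case we may assume that $v>0$. Let $\pi:M\to Y$ be the projection and let $t$ be the height. For a unit vector $e\in TM$,
\[
|d\pi(e)|^2=1-\langle e,\nabla t\rangle^2\geq1-|\nabla t|^2=v^2.
\]
By Lemma \ref{lem:complete} the metric $v^2g_M$ is complete, so $\pi^*g_Y$ is a complete metric. Thus $\pi$ is a covering of the closed simply connected manifold $Y$. Then $M$ is compact, and this final contradiction proves the theorem.
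\end{proof}

\section{Appendix: Green potential estimates}

Here $n=3$, and we use only completeness, stability, $q\not\equiv0$, and the bound $\Ric_M\geq-\frac23q\geq-C$. Estimates of this kind were developed by Cabr\'e, Catino, Mari, Mastrolia and Roncoroni \cite{CCMMR}; see also \cite[Section 3]{HW5}. We prove the two that we need.

Choose a nonzero function $\rho\in C_c^\infty(M)$ with $0\leq\rho\leq q$. On a smooth exhaustion of $M$, solve $-\Delta G_j=\rho$ with zero boundary values, and extend $G_j$ by zero. By stability,
\[
\int_M|\nabla G_j|^2=\int_M\rho G_j\leq\Big(\int_M\rho\Big)^{1/2}\Big(\int_M|\nabla G_j|^2\Big)^{1/2}.
\]
The functions $G_j$ increase, and $\int|\nabla(G_i-G_j)|^2=\int\rho(G_i-G_j)$ for $i>j$. Hence they converge to a smooth function $G>0$ with $-\Delta G=\rho$, and $\nabla G_j\to\nabla G$ in $L^2(M)$.

\begin{lemma}\label{lem:L4}
The function $\sigma=|\nabla\log G|$ is bounded, and $\int_M|\nabla\sigma|^2+\sigma^4<\infty$.
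\end{lemma}

\begin{proof}
Boundedness follows from the Cheng--Yau gradient estimate \cite{CY}. For $\varepsilon\in(0,1)$ put $h=\log(G+\varepsilon)$ and $s=|\nabla h|$. Let $a=s^{-2}\nabla^2h(\nabla h,\nabla h)$, with $a=0$ where $s=0$. Outside the support of $\rho$ we have $\Delta h=-s^2$, and so $s^4\leq3|\nabla^2h|^2$. The trace of $\nabla^2h$ on $(\nabla h)^\perp$ is $-s^2-a$. Hence $|\nabla^2h|^2\geq|\nabla s|^2+\frac12(s^2+a)^2$, and
\[
T:=|\nabla^2h|^2-\tfrac12s^4-s^2a\geq|\nabla s|^2\geq a^2.
\]

Let $\zeta\geq0$ be a compactly supported cutoff vanishing near the support of $\rho$, and put
\[
\mathcal E=\int_M\zeta|\nabla\zeta|\,s|\nabla^2h|+s^2|\nabla\zeta|^2.
\]
The integrated Bochner formula, together with stability for $\zeta s$, gives
\[
\int_M\zeta^2(|\nabla^2h|^2-s^4)\leq\frac23\int_Mq\zeta^2s^2+C\mathcal E\leq\frac23\int_M\zeta^2|\nabla s|^2+C\mathcal E.
\]
Since $\dive(s^2\nabla h)=2s^2a-s^4$, we also have
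\begin{equation}\label{eq:mixed}
\Big|\int_M\zeta^2(2s^2a-s^4)\Big|\leq C\mathcal E.
\end{equation}
Together these give $\int\zeta^2T\leq\frac23\int\zeta^2T+C\mathcal E$, so $\int\zeta^2T\leq C\mathcal E$. Then \eqref{eq:mixed} gives $\int\zeta^2s^4\leq C\mathcal E$, and hence $\int\zeta^2|\nabla^2h|^2\leq C\mathcal E$. By Young's inequality,
\[
\int_M\zeta^2|\nabla^2h|^2\leq C\int_Ms^2|\nabla\zeta|^2.
\]
Take $\zeta$ to be a fixed inner cutoff times an outer cutoff with gradient at most $1/R$. The outer one contributes at most $C(\varepsilon R)^{-2}\int|\nabla G|^2$, and the inner one is bounded independently of $\varepsilon$. Let $R\to\infty$ and then $\varepsilon\to0$. We obtain $\nabla^2\log G\in L^2(M)$, which proves the lemma.
\end{proof}

Completeness statements of the next type go back to Fischer-Colbrie \cite{FC}; see also \cite{CMR}.

\begin{lemma}\label{lem:complete}
If $u>0$ solves $\Delta u+qu=0$, then the metric $u^2g_M$ is complete.
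\end{lemma}

\begin{proof}
Since $u$ is superharmonic, the maximum principle applied to $G_j$ gives $G\leq Cu$. We show that also $|\nabla\log G|\leq Cu$.

Put $z=|\nabla G|^{1/2}$. Where $z>0$ and outside the support of $\rho$, the Bochner formula and the refined Kato inequality give $\Delta z\geq-\frac13qz$. On the other hand, $\Delta\sqrt{uG}\leq-\frac12q\sqrt{uG}$. Choose $C_0$ so large that $y=(z-C_0\sqrt{uG})_+$ vanishes near the support of $\rho$. Then $y$ is locally Lipschitz, and $\Delta y\geq-\frac13qy$ weakly on $M$. Testing with $y^3\zeta^2$ and using stability, we get
\[
\int_M3\zeta^2y^2|\nabla y|^2+2\zeta y^3\langle\nabla y,\nabla\zeta\rangle\leq\frac13\int_M|\nabla(\zeta y^2)|^2.
\]
The coefficient of $\zeta^2y^2|\nabla y|^2$ on the right is $\frac43<3$. Hence $\int\zeta^2y^2|\nabla y|^2\leq C\int y^4|\nabla\zeta|^2$. Since $y^4\leq|\nabla G|^2$ is integrable, $y$ is constant, and therefore zero. This proves that $|\nabla\log G|\leq C_0^2u$.

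Now consider a curve of finite length in $u^2g_M$. Along it $\log G$ is bounded, so $u\geq G/C$ is bounded away from zero. The curve thus has finite length in $g_M$ and cannot diverge.
\end{proof}

\begin{thebibliography}{CCMMR}

\bibitem[APX]{APX} G. Antonelli, M. Pozzetta and K. Xu, \emph{A sharp spectral splitting theorem}, arXiv:2412.12707.

\bibitem[AX]{AX} G. Antonelli and K. Xu, \emph{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.

\bibitem[BCN]{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 69--94.

\bibitem[BBI]{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem[Bu]{Buser} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 213--230.

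\bibitem[CCMMR]{CCMMR} X. Cabr\'e, G. Catino, L. Mari, P. Mastrolia and A. Roncoroni, \emph{Gradient estimates for the Green kernel under spectral Ricci bounds, and the stable Bernstein theorem in $\R^4$}, arXiv:2604.14393.

\bibitem[CMMR]{CMMR} G. Catino, L. Mari, P. Mastrolia and A. Roncoroni, \emph{Criticality, splitting theorems under spectral Ricci bounds and the topology of stable minimal hypersurfaces}, arXiv:2412.12631.

\bibitem[CMR]{CMR} G. Catino, P. Mastrolia and A. Roncoroni, \emph{Two rigidity results for stable minimal hypersurfaces}, Geom. Funct. Anal. \textbf{34} (2024), 1--18.

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. (2) \textbf{96} (1972), 413--443.

\bibitem[CY]{CY} S. Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

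\bibitem[CL1]{CL} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

\bibitem[CL2]{CLbubble} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. (2) \textbf{199} (2024), 707--740.

\bibitem[CLMS]{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem[CLS]{CLS} O. Chodosh, C. Li and D. Stryker, \emph{Complete stable minimal hypersurfaces in positively curved $4$-manifolds}, arXiv:2202.07708.

\bibitem[FC]{FC} D. Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. \textbf{82} (1985), 121--132.

\bibitem[FCS]{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

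\bibitem[GW]{GW} R. E. Greene and H. Wu, \emph{On the subharmonicity and plurisubharmonicity of geodesically convex functions}, Indiana Univ. Math. J. \textbf{22} (1973), 641--653.

\bibitem[HaW]{HangWang} F. Hang and X. Wang, \emph{Vanishing sectional curvature on the boundary and a conjecture of Schroeder and Strake}, Pacific J. Math. \textbf{232} (2007), 283--287.

\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[HLW]{HLW} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem[HW1]{HW4} H. Hong and G. Wang, \emph{Stable minimal hypersurfaces in positively curved $4$-manifolds}, arXiv:2608.22261.

\bibitem[HW2]{HW5} H. Hong and G. Wang, \emph{Stable minimal hypersurfaces in positively curved $5$-manifolds}, arXiv:2612.28876.

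\bibitem[HWu]{HongWu} H. Hong and Y. Wu, \emph{Stable free boundary minimal hypersurfaces in $\mathbb B^5$ and $\mathbb B^6$}, arXiv:2608.14037.

\bibitem[Ma]{Mazet} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem[SSi]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, 209--228.

\bibitem[SSt]{SchroederStrake} V. Schroeder and M. Strake, \emph{Rigidity of convex domains in manifolds with nonnegative Ricci and sectional curvature}, Comment. Math. Helv. \textbf{64} (1989), 173--186.

\bibitem[ShY]{ShenYe} Y. Shen and R. Ye, \emph{On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. \textbf{85} (1996), 109--116.

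\end{thebibliography}

\end{document}
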